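# A smooth force for which the Oldroyd-B model has no regular stationary state

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this article, we show that the stationary Oldroyd-B equations may have no regular solution although all the data are smooth. In any bounded three-dimensional domain with no-slip walls, and for any Reynolds number, Weissenberg number and viscosity ratio, we construct a smooth, compactly supported, time-independent force for which there is exactly one stationary solution with Lipschitz velocity. Its stress is unbounded along a segment, and it attracts every global solution. The flow therefore blows up, in finite or infinite time, from every initial condition. This gives an instance of the high Weissenberg number problem that is due to the model and not to its discretization.

**Key words.** Viscoelastic fluids; Oldroyd-B model; Weissenberg number; stationary states; coil-stretch transition; long-time behavior.

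## 1. Introduction

### 1.1. Stationary states and the high Weissenberg number problem

By Leray's theorem, the Navier–Stokes equations in a smooth bounded domain with no-slip walls have a smooth stationary solution for every smooth force. For the Oldroyd-B model, stationary solutions are known to exist for small forces [13]. The question for large forces is a long-standing one. We refer to the survey [15], and to [6] for the model with stress diffusion.

The question matters in practice, because computations of steady flows break down when the Weissenberg number grows. Boyaval, Lelièvre and Mangoubi [5] list three possible explanations:

1. the model has no stationary state;
2. its solutions lose regularity;
3. the scheme is at fault.

They address the third by designing schemes which dissipate the free energy. We prove that the first two do occur, in the class of regular solutions, in a closed container and with smooth data.

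The suspected mechanism is classical. In a prescribed extensional flow, the stress is singular along the streamline leaving the stagnation point. It becomes unbounded when the product of the strain rate and the relaxation time reaches $1/2$ [12, 14, 2]. Thomases and Shelley [16] observed such structures in simulations of the coupled system driven by a smooth force. See also the asymptotic analysis [3], and the computations [1] for the flow past a cylinder.

These works do not exclude a regular stationary state. The stress acts on the flow, and it could lower the strain rate or remove the stagnation point. To rule this out, one must control all solutions, including those with a very large stress on a very small set. The available global stability results for driven polymeric flows require smallness assumptions [10, 4], and the usual energy method is known to fail [7].

### 1.2. Mathematical setting

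Let $\mathcal D\subset\mathbb R^3$ be a bounded Lipschitz domain, and let $\mathrm{Re}\ge0$, $\mathrm{Wi}>0$, $\varepsilon\in(0,1)$. The velocity $u$, the pressure $p$ and the conformation tensor $\sigma$ satisfy

$$
\begin{cases}
\mathrm{Re}\,(\partial_tu+u\cdot\nabla u)=-\nabla p+(1-\varepsilon)\Delta u+\frac{\varepsilon}{\mathrm{Wi}}\operatorname{div}\sigma+f,\\
\operatorname{div}u=0,\qquad u|_{\partial\mathcal D}=0,\\
\partial_t\sigma+u\cdot\nabla\sigma=(\nabla u)\sigma+\sigma(\nabla u)^T-\frac1{\mathrm{Wi}}(\sigma-I).
\end{cases}\tag{1}
$$

**Definition 1.1.** A *global solution* is a distributional solution of (1) such that $\sigma$ is symmetric positive semidefinite and, for all $T<\infty$,

$$u\in L^2(0,T;H^1_0)\cap L^1(0,T;W^{1,\infty}),\qquad \mathrm{Re}\,u\in C([0,T];L^2),\qquad\sigma\in C([0,T];L^2).$$

A *stationary solution* is a global solution which does not depend on time.

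The strong solutions of [9, 13] have this regularity, and so do solutions which are classical up to the boundary.

### 1.3. Results and outline

**Theorem 1.1.** *For all $\mathcal D$, $\mathrm{Re}$, $\mathrm{Wi}$, $\varepsilon$ as above, there exist $f\in C_c^\infty(\mathcal D)$ and a stationary solution $(U,\Sigma)$ of (1) with the following properties.*

1. *$U\in C^1$, and $\Sigma$ is positive definite and belongs to $L^p$ for all $p<\infty$. Both are smooth outside a closed segment contained in $\mathcal D$. Let $e$ be the direction of this segment and $\rho$ the distance to it. Near its midpoint,*
$$\Sigma=4\ln(1/\rho)\,e\otimes e+\text{a smooth tensor field}.$$
2. *There is no other stationary solution. In particular, there is none in $W^{1,\infty}\times L^\infty$.*
3. *Every global solution satisfies $\int_0^\infty\|\nabla(u-U)\|_{L^2}^2dt<\infty$ and, as $t\to\infty$,*
$$\sigma(t)\to\Sigma\ \text{ in measure},\qquad\|\sigma(t)\|_{L^\infty}\to\infty .$$
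4. *For every $M$ there is $\delta>0$ such that, if $\|g\|_{H^{-1}}\le\delta$, every global solution with force $f+g$ satisfies $\limsup_{t\to\infty}\|\sigma(t)\|_{L^\infty}\ge M$.*

The proof has three ingredients.

- In Section 2, we introduce flows which are linear and exactly at the coil-stretch threshold near a point, and whose strain rate decreases slowly in the logarithm of the distance to that point.
- In Section 3, we show that the elastic stress can transfer almost no energy to a perturbation of such a flow, whatever the size of the perturbation. This is the main estimate. It must hold although the reference stress is singular and there is no damping near the stagnation point.
- In Section 4, we correct the flow in a thin tube around the singular segment, so that the force which sustains it is smooth.

Section 5 concludes the proof and discusses its scope. Three auxiliary lemmas are proved in the appendices.

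We use the classical integral form of the constitutive law. We also use the fact that the columns of the deformation gradient are divergence free, as in [11]. Comparing two polymer configurations in $L^2$ is in the spirit of the coupling method of [10].

### 1.4. Notation and auxiliary results

After a translation and a change of units, the closed unit ball is contained in $\mathcal D$ and (1) reads

$$
\begin{aligned}
R(\partial_tu+u\cdot\nabla u)&=-\nabla p+\Delta u+G\operatorname{div}\sigma+f,\\
\partial_t\sigma+u\cdot\nabla\sigma&=(\nabla u)\sigma+\sigma(\nabla u)^T-2(\sigma-I),
\end{aligned}\tag{2}
$$

with $R\ge0$ and $G=2\varepsilon/(1-\varepsilon)$. We write $x=(y,z)\in\mathbb R^2\times\mathbb R$, $\rho=|y|$ and $r=|x|$. The *axis* is $\{\rho=0\}$, with direction $e_z$. In Sections 2 and 3, the constants $C$, and those implicit in $\lesssim$, depend only on $\mathcal D$.

Let $X_{t,s}$ be the flow of $u$ from time $s$ to time $t$. It is bi-Lipschitz and preserves volume. With $F_{t,s}=(\nabla X_{t,s})\circ X_{s,t}$, integration along characteristics gives

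$$
\sigma(t)=e^{-2t}F_{t,0}\,(\sigma(0)\circ X_{0,t})\,F_{t,0}^T+2\int_0^te^{-2(t-s)}F_{t,s}F_{t,s}^T\,ds.\tag{3}
$$

We denote the weak $L^{3/2}$ norm by

$$[g]=\sup_A|A|^{-1/3}\int_A|g|.$$

It is invariant under volume-preserving maps, and $[g]\le\|g\|_{L^{3/2}}$. The following lemma is proved in Appendix A.

**Lemma 1.1.** *Let $v\in H^1_0(\mathcal D)$, let $X$ be a volume-preserving bijection of $\mathcal D$, and let $0\le m\le1$. Then*

$$\int|v\circ X|^2|g|\lesssim[g]\,\|\nabla v\|_{L^2}^2,\tag{4}$$

$$[gm]\le\|g\|_{L^{7/4}}\Big(\int m^2\Big)^{2/21},\qquad\Big\|\frac{1_{r>r_1}}{r\rho}\Big\|_{L^{7/4}}\lesssim r_1^{-2/7},\qquad\Big[\frac1{r\rho}\Big]\lesssim1.\tag{5}$$

## 2. Slowly varying flows at the coil-stretch threshold

### 2.1. Definition and pointwise bounds

Let $Q=0$ on $(-\infty,-1]$, $Q=1$ on $[0,\infty)$, and

$$Q(t)=\Big(1+\exp\Big(\frac1t+\frac1{1+t}\Big)\Big)^{-1}\qquad(-1<t<0).$$

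For a small parameter $\eta>0$, set

$$r_*=e^{-1/\eta},\qquad q=Q(\eta\ln r),\qquad a=1-q,\qquad k=q/2 .$$

A stream function $\psi(\rho,z)$ defines the divergence-free field with components $U_z=\rho^{-1}\partial_\rho\psi$ and $U_\rho=-\rho^{-1}\partial_z\psi$. Let $U_0$ be the field defined by $\psi_0=\frac12az\rho^2$. It is smooth and vanishes for $r\ge1$. For $r\le r_*$ it equals $Kx$, where $K=\operatorname{diag}(-\frac12,-\frac12,1)$.

**Definition 2.1.** A field $U=U_0+U_1$ is *admissible* if $U_1$ is defined by a stream function, is smooth off the axis, vanishes for $|z|\le r_*$, and satisfies

$$|\nabla^jU_1|\le r_*^2\,qa\,\rho^{1.99-j}\qquad(0\le j\le3).\tag{6}$$

Admissible fields belong to $C^1\cap W^{2,100}$.

**Lemma 2.1.** *Let $\eta$ be small enough and let $U$ be admissible. Then*

$$w\cdot(\nabla U)w\le(1-k)|w|^2\qquad(w\in\mathbb R^3),\tag{7}$$

$$|\nabla U-aK|+\Big|\frac{U_z}z-a\Big|+\Big|\frac{U_\rho}\rho+\frac a2\Big|+\rho|\nabla^2U|\lesssim\eta\,1_{r_*\le r\le1},\tag{8}$$

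$$|\nabla^2U|\le\omega\sqrt k,\qquad\omega:=C\big(\eta/r+r_*\rho^{-1/100}\big)1_{r_*\le r\le1}.\tag{9}$$

*Moreover, the function $H:=\omega^2+|\nabla^2U|/\rho+|\nabla^3U|$ satisfies*

$$H\lesssim\frac{\eta(\eta+\sqrt k)}{r\rho}1_{r\ge r_*}+H_1,\qquad\|H_1\|_{L^{7/4}}\lesssim r_*.\tag{10}$$

*Proof of Lemma 2.1.* Primes denote derivatives with respect to $\ln r$. We have $|Q^{(j)}|\le C_j\sqrt Q$, and $Q$ is increasing on $(-1,0)$ and convex near $-1$. Hence

$$|q^{(j)}|\lesssim\eta\sqrt q\quad(1\le j\le4),\qquad q'\ge0,\qquad q''\ge-C\eta^2q.$$

With $\theta=\rho/r$ and $\phi=z/r$,

$$U_{0,z}=z\big(a+\tfrac12a'\theta^2\big),\qquad U_{0,\rho}=-\tfrac\rho2\big(a+a'\phi^2\big).$$

Thus $|\nabla U_0-aK|+r|\nabla^2U_0|+r^2|\nabla^3U_0|\lesssim\eta\sqrt q$. Together with (6), these formulae give (8)–(10), with $H_1=r_*\rho^{-1.01}$.

For (7), we compute

$$1-\partial_zU_{0,z}=q+q'\big(\tfrac12\theta^2+\phi^4\big)+\tfrac12q''\theta^2\phi^2\ge(1-C\eta^2)q.$$

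The transverse block of the symmetric part of $I-\nabla U_0$ is at least $1-C\eta$, and its mixed entries are $O(\eta\sqrt q)$. This symmetric part is therefore at least $\frac34q$. Since $|\nabla U_1|\le q/4$, (7) follows. ∎

As $a=1-2k$ and $k\le\frac12$, (8) implies

$$U_z/z\ge\tfrac14-k,\qquad U_\rho/\rho\le k-\tfrac14.\tag{11}$$

So wherever the damping rate $k$ is small, the flow expands along the axis and contracts towards it.

### 2.2. The reference configuration

Let $Y_t$ be the flow of an admissible $U$, and let $\bar F_t=(\nabla Y_t)\circ Y_{-t}$. For a fixed unit vector $e$, set

$$\bar B_t=e^{-t}\bar F_te,\qquad\bar m_t=\exp\Big(-\int_0^tk\circ Y_{-s}\,ds\Big).$$

The field $\bar B_t$ is divergence free and smooth off the axis. It solves $(\partial_t+U\cdot\nabla)\bar B=(\nabla U-I)\bar B$, so $|\bar B_t|\le\bar m_t\le1$ by (7). The stress associated with $U$ is

$$\Sigma=2\int_0^\infty e^{-2t}\bar F_t\bar F_t^T\,dt.\tag{12}$$

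By Lemma 3.1 below, this integral converges in $L^p$ for every $p<\infty$.

**Lemma 2.2.** *For all $t\ge0$, we have $\rho|\nabla\bar B_t|\lesssim1$.*

*Proof of Lemma 2.2.* Along a trajectory of $U$,

$$\frac d{dt}\nabla\bar B=(\nabla U-I)\nabla\bar B-\nabla\bar B\,\nabla U+\nabla^2U\,\bar B.$$

By (7) and (8), the function $w=\rho|\nabla\bar B|+\bar m$ satisfies $\dot w\le(C\eta1_{r\ge r_*}-k)w$, with $w(0)=1$.

Let $\Lambda=\ln(z^2+r_*^2)-\ln(\rho^2+r_*^2)$. Then $|\Lambda|\lesssim1/\eta$, and (11) gives $U\cdot\nabla\Lambda\ge\frac141_{r\ge r_*}-4k$. Along the trajectory, we therefore have

$$\int_0^t1_{r\ge r_*}\lesssim\frac1\eta+\int_0^tk.$$

For small $\eta$, this yields $w\lesssim1$. ∎

## 3. A relative energy estimate

### 3.1. Statement

By (3), the stress is a superposition of tensors $B\otimes B$, one for each time of creation and each coordinate direction. We compare each of them with its counterpart in (12).

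**Proposition 3.1.** *For $\eta$ small enough, there is a bounded function $\kappa\ge0$, depending only on $\eta$ and $\mathcal D$, with $\int_0^\infty\kappa\lesssim\eta^{1/4}$ and the following property. Let $U$ be admissible, and let $u\in L^2(0,T;H_0^1)\cap L^1(0,T;W^{1,\infty})$ be divergence free. Set*

$$v=u-U,\qquad E(t)=\|\nabla v(t)\|_{L^2}^2,\qquad B_t=e^{-t}F_{t,0}e.$$

*Then*

$$J:=\int_0^T\!\!\int_{\mathcal D}(B\otimes B-\bar B\otimes\bar B):\nabla v\ \ge\ -\int_0^T\kappa(t)E(t)\,dt.$$

The field $u$ is not assumed to solve any equation, nor to be close to $U$.

In the rest of this section, we extend $u$ by $U$ for $t>T$, and we assume $v\not\equiv0$. All fields are evaluated along the trajectories $X_t=X_{t,0}$ of $u$. A dot denotes the derivative along these trajectories.

Almost every trajectory avoids the axis. Indeed, after a change of time variable, the initial points of those which meet it in a bounded time interval lie in a Lipschitz image of a two-dimensional set.

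### 3.2. Decay along perturbed trajectories

The field $u$ may trap particles in the ball $\{r\le r_*\}$, where $k=0$. We therefore compare $B$ and $\bar B$ only up to a stopping time. Set

$$L_0=300/\eta,\qquad\vartheta(t)=(r_*/t^2)^{11},$$

$$L=\inf\Big\{t\ge L_0:\int_0^tE\ge\vartheta(t)\Big\}<\infty,\qquad\mathcal E=\int_0^LE.$$

We have $\mathcal E\ge\vartheta(L)$, with equality if $L>L_0$. For small $\eta$ and $t\ge L_0$, we also have $e^{-t/24}\le t^{-2}\vartheta(t)$. In particular,

$$e^{-L/24}\le L^{-2}\mathcal E.\tag{13}$$

For $t\le L$, define

$$m_t=\exp\Big(-\int_0^tk(X_s)ds\Big),\qquad V(t)=\int_0^Le^{-|t-s|/4}|v(s,X_s)|\,ds,$$

and let $\tilde E(t)=\int_0^Le^{-|t-s|/4}E(s)\,ds$. The Cauchy–Schwarz inequality and (4) give

$$\int V(t)^2|g|\lesssim[g]\,\tilde E(t).\tag{14}$$

**Lemma 3.1.** *For $0<t\le L$,*

$$\rho\,m_t\lesssim e^{-t/4}+V(t),\qquad\int m_t^2\lesssim e^{-t/6}+\mathcal E/t.\tag{15}$$

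*Moreover, $\int\bar m_t^2\lesssim e^{-t/6}$ for all $t\ge0$.*

*Proof of Lemma 3.1.* By (11),

$$\frac d{dt}(\rho m)\le-\frac14\rho m+|v|,\qquad\frac d{dt}\frac{|z|}m\ge\frac14\frac{|z|}m-\frac{|v|}m.$$

The first inequality gives the first bound in (15). We integrate the second from $s$ to $t$, and use that $m$ is nonincreasing and at most $1$. This gives $|z(X_s)|\,m_t\lesssim e^{-(t-s)/4}+V(s)$. Hence

$$|X_s|\,m_t\lesssim e^{-t/12}+V(s)\qquad(t/3\le s\le2t/3).$$

By (14) with $g=|X_s|^{-2}$, we get $\int m_t^2\lesssim e^{-t/6}+\tilde E(s)$. Averaging over $s$ proves (15). The same computation with $v=0$ applies to $\bar m_t$, for any $t$. ∎

Define

$$n(t)=\begin{cases}\eta,&t\le\eta^{-3/4},\\\eta^{5/4},&\eta^{-3/4}<t\le L_0,\\t^{-2},&t>L_0,\end{cases}\qquad\tilde n(t)=\int_0^\infty e^{-|t-s|/4}n(s)\,ds.$$

Both functions have integral $O(\eta^{1/4})$.

**Lemma 3.2.** *We have $[Hm_t]\lesssim n(t)$ for $t\le L$, and $[H\bar m_t]\lesssim n(t)$ for all $t$.*

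*Proof of Lemma 3.2.* We treat $m_t$. The proof for $\bar m_t$ is the same. By (5) and (10), $[H]\lesssim\eta$, which settles the first range of times.

If $L_0<t\le L$, then $\mathcal E=\vartheta(L)\le\vartheta(t)$, so $\int m_t^2\lesssim\vartheta(t)$. By (5) and (10),

$$[Hm_t]\lesssim r_*^{-2/7}(r_*/t^2)^{22/21}\le t^{-2}.$$

It remains to treat $\eta^{-3/4}<t\le L_0$. The term $H_1$ contributes $O(r_*)$, so we consider only the first term in (10). Define $r_0$ by $k(r_0)=\eta^{1/2}$. Let $A$ be the set of particles which spend at least half of $[0,t]$ in $\{r\le r_0\}$. By incompressibility, $|A|\lesssim r_0^3$. We distinguish three sets of particles.

- Outside $A$, we have $m_t\le\exp(-\eta^{-1/4}/2)\lesssim\eta^{1/4}$. The contribution is $O(\eta^{5/4})$.
- Where $|X_t|\le r_0/\eta$, we have $\sqrt k\le\eta^{1/4}+C\eta\ln(1/\eta)$. The contribution is again $O(\eta^{5/4})$.
- On the rest of $A$, (5) bounds the contribution by $C\eta\,(r_0/\eta)^{-2/7}|A|^{2/21}\lesssim\eta^{9/7}$. ∎

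### 3.3. Proof of Proposition 3.1

**Step 1: the energy inequality.** We have $\dot B=(\nabla u-I)B$. We introduce an intermediate field, which is transported by $u$ but stretched by $U$:

$$\dot{\tilde B}=(\nabla U-I)\tilde B,\qquad\tilde B_0=e.$$

By (7), $|\tilde B|\le m$. As a function of the initial position, $\tilde B_t$ belongs to the algebra $W^{1,100}$.

Let $\partial_e$ denote the derivative with respect to the initial position in the direction $e$. Thus $B=e^{-t}\partial_eX_t$. Set

$$N=e^{-t}\partial_e\tilde B,\qquad\bar N=(\bar B\cdot\nabla)\bar B.$$

Both fields vanish at $t=0$, and

$$
\begin{aligned}
\dot N&=(\nabla U-2I)N+\nabla^2U[\tilde B,B],\\
(\partial_t+U\cdot\nabla)\bar N&=(\nabla U-2I)\bar N+\nabla^2U[\bar B,\bar B].
\end{aligned}\tag{16}
$$

Since $v$ vanishes on $\partial\mathcal D$, integration by parts gives

$$\int\tilde B\cdot(\nabla v)B=-\int v\cdot N,\qquad\int\bar B\cdot(\nabla v)\bar B=-\int v\cdot\bar N.$$

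Let $\chi$ be the continuous function equal to $1$ on $[0,L/2]$, affine on $[L/2,L]$, and zero afterwards. The field $b=B-\chi\tilde B$ vanishes at $t=0$ and satisfies

$$\dot b=(\nabla U-I)b+(\nabla v)B+|\chi'|\tilde B.$$

We multiply by $b$ and integrate, using (7) and $b\cdot\tilde B\le B\cdot\tilde B$. This gives

$$J\ge\mathcal K-I_1-I_2-I_3,\qquad\mathcal K=\int_0^L\!\!\int k|b|^2,\tag{17}$$

where

$$I_1=\int_0^L\chi\int v\cdot(N-\bar N),\qquad I_2=\frac2L\int_{L/2}^L\int B\cdot\tilde B,\qquad I_3=\int_{L/2}^\infty\int\bar m^2|\nabla v|.$$

Set $\mathcal P=\int_0^L(n+\tilde n)(E+\tilde E)$. By (9), (14) and Lemma 3.2,

$$\int_0^L\!\!\int V|\nabla^2U|\,m|b|\lesssim\mathcal K^{1/2}\mathcal P^{1/2}.\tag{18}$$

Using also the first bound in (15) for one factor $m$, we get

$$\int_{L/4}^L\int V|\nabla^2U|\,m^2\lesssim\int_{L/4}^L\int(V^2+e^{-t/2})Hm\lesssim\mathcal P+e^{-L/8}.\tag{19}$$

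**Step 2: the term $I_1$.** The difference $w=\tilde B-\bar B$ solves $\dot w=(\nabla U-I)w-(v\cdot\nabla)\bar B$, and $|w|\le2$. By (7), (11) and Lemma 2.2,

$$\frac d{dt}(\rho|w|)\le-\frac14\rho|w|+|v|\big(|w|+\rho|\nabla\bar B|\big)\le-\frac14\rho|w|+C|v|.$$

Therefore

$$\rho\,|\tilde B-\bar B|\lesssim V.\tag{20}$$

Next we differentiate the second equation in (16). By (7), (8) and Lemma 2.2, along the trajectories of $U$,

$$\frac d{dt}|\nabla\bar N|\le-\frac14|\nabla\bar N|+CH\bar m.$$

Lemma 3.2 then gives $[\nabla\bar N_t]\lesssim\tilde n(t)$.

Along the trajectories of $u$, we have $\frac d{dt}(N-\bar N)=(\nabla U-2I)(N-\bar N)+S$, with

$$S=\nabla^2U[\tilde B,b]+(\chi-1)\nabla^2U[\tilde B,\tilde B]+\nabla^2U[\tilde B-\bar B,\tilde B+\bar B]-(v\cdot\nabla)\bar N.$$

Thus $|N-\bar N|(t)\le\int_0^te^{-(t-s)}|S(s)|\,ds$, and so $I_1\le\int_0^L\int V|S|$.

The first two terms of $S$ are covered by (18) and (19). By (20), the third contributes at most $C\iint V^2H(m+\bar m)\lesssim\mathcal P$. The fourth contributes at most $\iint(V^2+|v|^2)|\nabla\bar N|\lesssim\mathcal P$. Hence

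$$I_1\lesssim\mathcal K^{1/2}\mathcal P^{1/2}+\mathcal P+e^{-L/8}.\tag{21}$$

**Step 3: the term $I_2$.** The quantity $\mathcal K$ does not control $B$ where $k=0$. We avoid that region by another integration by parts. On $\partial\mathcal D$, the map $X_t$ is the identity and $\tilde B=e^{-t}e$. It follows that

$$\int B\cdot\tilde B=e^{-2t}|\mathcal D|-\int X_t\cdot N.$$

By (16) and $|B|\le|b|+m$,

$$I_2\lesssim e^{-L}+\frac1L\int_{L/2}^L\int_0^t\int e^{-(t-s)}|X_t|\,\Big(|\nabla^2U|\,m\,(|b|+m)\Big)(s)\ dx\,ds\,dt.$$

Since $\|\omega\|_{L^2}\lesssim1$, the times $s\le L/4$ contribute at most $Ce^{-L/8}(\mathcal K^{1/2}+1)$.

Now let $s\ge L/4$. By (7) and $U(0)=0$, we have $x\cdot U\le r^2$. Thus

$$e^{-(t-s)}|X_t|\le\min\big(|X_s|+V(s),\ Ce^{-(t-s)}\big).$$

We use the first bound for $t-s\le1/\eta$ and the second afterwards. Wherever $\nabla^2U(X_s)\ne0$, we have $|X_s|\ge e^{-1/\eta}$, and therefore

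$$\int_s^Le^{-(t-s)}|X_t|\,dt\lesssim\eta^{-1}\big(|X_s|+V(s)\big).$$

As $\eta L\ge1$, the part containing $V$ is bounded by (18) and (19). We are left with

$$I_2'=\frac1{\eta L}\int_{L/4}^L\int(r\omega m)\,\sqrt k\,(|b|+m).$$

Let $\mu=\mathcal E/L$. By (13) and (15), $\int m_s^2\lesssim\mu$ for $L/4\le s\le L$. Since $\dot m=-km$, we also have $\int_{L/4}^L\int km^2\lesssim\mu$. Hölder's inequality and the lower bound $\mu\ge r_*^{11}L^{-23}$ give

$$\int(r\omega m_s)^2\lesssim\eta^2\mu+r_*^2\mu^{49/50}\lesssim\eta^2L^{1/2}\mu.$$

The Cauchy–Schwarz inequality now yields

$$I_2'\lesssim L^{-1/4}\mu^{1/2}\big(\mathcal K^{1/2}+\mu^{1/2}\big).\tag{22}$$

**Step 4: conclusion.** By Lemma 3.1,

$$I_3\lesssim\int_{L/2}^\infty e^{-t/12}E^{1/2}\lesssim e^{-L/24}+\int_{L_0/2}^\infty e^{-t/12}E.$$

We insert all these bounds in (17), absorb $\mathcal K$ by Young's inequality, and use (13). The result is

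$$J\ge-C\Big(\mathcal P+L^{-5/4}\mathcal E+\int_{L_0/2}^\infty e^{-t/12}E\Big).$$

The last two terms are at most $C\int_0^\infty\max(t,L_0)^{-5/4}E$. The proposition thus holds with

$$\kappa(t)=C\Big((n+\tilde n)(t)+\int_0^\infty e^{-|t-s|/4}(n+\tilde n)(s)\,ds+\max(t,L_0)^{-5/4}\Big).\qquad∎$$

## 4. Construction of a smooth force

The stress (12) is singular on the axis, so the force sustaining $U_0$ has no reason to be smooth. We use the correction $U_1$ to cancel its singular part to all orders. In this section and in Appendices B and C, $\eta$ is small and fixed, and constants may depend on $\eta$, $R$ and $G$.

**Proposition 4.1.** *There exist an admissible $U$ and a pressure $p$ such that, with $\Sigma$ given by (12),*

$$f=R\,U\cdot\nabla U-\Delta U+\nabla p-G\operatorname{div}\Sigma$$

*is smooth and supported in $\{r\le1\}$. The tensor $\Sigma$ is smooth outside $\{\rho=0,\ |z|\le1\}$, and $\Sigma+4\ln\rho\;e_z\otimes e_z$ is smooth for $r<r_*$.*

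We write

$$\mathcal L_U\sigma=U\cdot\nabla\sigma-(\nabla U)\sigma-\sigma(\nabla U)^T+2(\sigma-I).$$

We first solve $\mathcal L_U\sigma=0$ to infinite order on the set

$$Z=\{z=0\}\cup\{\rho=0\}\cup\{r\ge1\},$$

and then remove the remainder.

On $(r_*,1)$, let $\tau(r)=(r-r_*)(1-r)$ and $\varpi=qa$. Near each endpoint, $\varpi$ is comparable to $e^{-c/\tau}$ for some $c>0$. We say that a function $h$ is *of class $\mathcal F$* at an endpoint if, near that endpoint, $|h^{(j)}|\le C_j\varpi\tau^{-C_j}$ for all $j$. This class is stable under differentiation and under multiplication by smooth functions. It contains $q$ at $r_*$ and $a$ at $1$. The next lemma is proved in Appendix B.

**Lemma 4.1.** *Let a scalar $g$, a matrix $M$ and a vector $h$ be of class $\mathcal F$ at $1$, with $|g|\ge c\varpi$ near $1$. Let $\Lambda$ be a constant diagonal matrix with positive entries, and consider*

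$$gw'+(\Lambda+M)w=h.$$

*If $g>0$, every solution is of class $\mathcal F$ at $1$. If $g<0$, at least one solution is.*

### 4.1. The axisymmetric equations

In the rest of this section, $s=\rho^2$. We write $U=Ae_z+Py$, so that $A=2\psi_s$ and $P=-\psi_z/s$. We look for

$$\sigma=\alpha\,e_z\otimes e_z+\beta\,(e_z\otimes y+y\otimes e_z)+\gamma\,(I-e_z\otimes e_z)+\xi\,y\otimes y,$$

with coefficients depending on $(z,s)$. With $D=A\partial_z+2Ps\partial_s$, the equation $\mathcal L_U\sigma=0$ reads

$$
\begin{aligned}
D\alpha&=2A_z\alpha+4sA_s\beta-2(\alpha-1),\\
D\beta&=(A_z+2sP_s-2)\beta+2A_s(\gamma+s\xi)+P_z\alpha,\\
D\gamma&=2P\gamma-2(\gamma-1),\\
D\xi&=2P_z\beta+4P_s(\gamma+s\xi)-2\xi.
\end{aligned}\tag{23}
$$

Moreover, $\Delta U+G\operatorname{div}\sigma-R\,U\cdot\nabla U=\Phi e_z+\Psi y$, where

$$
\begin{aligned}
\Phi&=2\partial_s\big(s(2A_s+G\beta)\big)+A_{zz}+G\alpha_z-R\,DA,\\
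\Psi&=P_{zz}+8P_s+4sP_{ss}+G(\beta_z+2\gamma_s+3\xi+2s\xi_s)-R(DP+P^2).
\end{aligned}\tag{24}
$$

### 4.2. Expansion on the plane $z=0$

Near this plane, $U=U_0$. We insert $\sigma=I+\sum_jz^j\sigma_j(\rho)$ in $\mathcal L_{U_0}\sigma=0$, using components in the cylindrical frame. This gives

$$-\tfrac12\rho a(\rho)\,\sigma_j'+(2+M_j)\sigma_j=h_j\qquad(0<\rho<1),$$

where $h_j$ is determined by $\sigma_0,\dots,\sigma_{j-1}$. Each term of $M_j$ and $h_j$ contains a Taylor coefficient of $U_0$ or $\nabla U_0$. By Lemma 4.1, we can successively choose solutions $\sigma_j$ of class $\mathcal F$ at $1$. We extend them by zero for $\rho\ge1$.

For $\rho\le r_*$, the flow is linear and $D=z\partial_z-s\partial_s$. Solving (23) explicitly, we find that the series is then of the form

$$\alpha=-2\ln s+S_1(zs),\quad\beta=sS_2(zs),\quad\gamma=\tfrac23+s^3S_3(zs),\quad\xi=s^2S_4(zs),\tag{25}$$

where the $S_i$ are formal power series. We may also read (25) as a series in $s$ with coefficients polynomial in $z$. We denote it by $\sigma^{\rm lin}$. It solves (23) with $U=Kx$ for all $z$.

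### 4.3. Expansion on the axis

We now use formal series $\sum_{n\ge0}s^nh_n(z,\lambda)$, where $\lambda=\ln s$ and each $h_n$ is a polynomial in $\lambda$. On the term of order $n$, the operator $s\partial_s$ acts as $n+\partial_\lambda$.

**Lemma 4.2.** *There are such series $\alpha,\beta,\gamma,\xi$ and*

$$\psi=\psi_0+\sum_{n\ge0}s^{n+2}w_n(z,\lambda),$$

*with coefficients smooth in $z\in\mathbb R$, which have the following properties.*

- *The equations (23) hold. With $p=\frac12\int_0^s\Psi\,ds$, the series $\Phi-p_z$ contains no logarithm.*
- *For $|z|\le r_*$, we have $w_n=0$ and $\sigma=\sigma^{\rm lin}$. For $|z|\ge1$, we have $w_n=0$ and $\sigma=I$.*
- *The coefficients of $w_n$ are of class $\mathcal F$ at $|z|=r_*$ and at $|z|=1$.*

*Proof of Lemma 4.2.* We treat $0<z<1$. Negative $z$ are treated in the same way. At order zero, $A=g(z):=za(z)>0$ and $P=-g'/2$. The unknown $w_n$ enters $A$ and $P$ at order $n+1$. It enters $A_s$ at order $n$, through

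$$W_n=2(n+1+\partial_\lambda)(n+2+\partial_\lambda)w_n.$$

The operator on the right is invertible on polynomials. We require $W_n$ to have no $\lambda^0$ term, and we denote by $\sharp$ the removal of that term.

Suppose that all unknowns of index less than $n$ have been found. We proceed in three steps. Each differential equation below is a finite linear system for the coefficients of a polynomial in $\lambda$, and is regular on $(0,1)$. We always take the solution which agrees with $\sigma^{\rm lin}$ on $(0,r_*]$. This is consistent, because for $(Kx,\sigma^{\rm lin})$ the expressions (24) contain no logarithm.

*(a)* At order $n$, the first and third equations of (23) determine $\alpha_n$ and $\gamma_n$. The coefficient $\gamma_0$ does not depend on $\lambda$, so $\Psi$ has no term of order $-1$. The series $\Psi$ is now known up to order $n-1$, and hence $p$ up to order $n$.

*(b)* The term of order $n$ in $\Phi-p_z$ is $2(n+1+\partial_\lambda)(2W_n+G\beta_n)$ plus known terms. It is independent of $\lambda$ if and only if

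$$2W_n=(T_n-G\beta_n)^\sharp,$$

for a known polynomial $T_n$. Substituting in the second equation of (23), we obtain

$$g\,\partial_z\beta_n+\big(2-g'(n+1+\partial_\lambda)\big)\beta_n+G\gamma_0\beta_n^\sharp=\text{known terms}.$$

This determines $\beta_n$, and then $w_n$.

*(c)* The last equation of (23) determines $\xi_n$.

It remains to examine the endpoints. The pair $(Kx,\sigma^{\rm lin})$ satisfies the same recursion with $\psi_0$ replaced by $zs/2$. The Taylor coefficients of $\psi_0-zs/2$ are of class $\mathcal F$ at $r_*$. Integration from $r_*$ preserves this class, because $\varpi\tau^{-C}$ is increasing there. By induction, $w_n$ and the coefficients of $\sigma-\sigma^{\rm lin}$ are of class $\mathcal F$ at $r_*$.

At $z=1$, we compare in the same way with the rest state $(0,I)$. By induction, the equations for the coefficients of $\sigma-I$ have the form of Lemma 4.1, with $g>0$ and with entries of $\Lambda$ in $\{2,2+G\}$. These coefficients, and those of $w_n$, are therefore of class $\mathcal F$ at $1$. ∎

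### 4.4. Proof of Proposition 4.1

Let $\chi_0$ be a smooth even cutoff, equal to $1$ near $0$ and supported in $[-\frac12,\frac12]$. We say that a function *has* a given expansion on the axis if, for every $M$, its difference with a long enough partial sum is $C^M$ and vanishes to order $M$ there. A smooth function is *flat* on a set if it vanishes there with all its derivatives.

**The velocity.** Let $\zeta(z)=\exp(-\tau(|z|)^{-1/2})$. For $r_*<|z|<1$, set

$$\psi_1=\sum_{n\ge0}\chi_0\Big(\frac s{\epsilon_n\zeta}\Big)s^{n+2}w_n(z,\ln s),$$

and set $\psi_1=0$ elsewhere.

Applying $\partial_z$ or $s\partial_s$ to the cutoff costs only powers of $1/\tau$, uniformly in $\epsilon_n$. On its support, $s\le\epsilon_n\zeta$. There, $s^{1/200}$ times any fixed powers of $1/\tau$ and $|\ln s|$ tends uniformly to zero with $\epsilon_n$. Given $\delta>0$, we can thus choose $\epsilon_n\le\delta$ such that the $n$-th term $\psi_{1,n}$ satisfies

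$$|\partial_z^i(s\partial_s)^j\psi_{1,n}|\le2^{-n}\delta\,\varpi(|z|)\,s^{n+1.995}\qquad(i+j\le n+4).$$

On the support of $\psi_1$, we have $r-|z|\lesssim\delta\zeta\lesssim\delta\tau^2$. Hence this support lies in the unit ball, and $\varpi(r)$ is comparable to $\varpi(|z|)$ on it. For small $\delta$, the field $U$ defined by $\psi=\psi_0+\psi_1$ is therefore admissible. By the formula for $U_{0,z}$, we may also ensure that

$$|\psi_1|\le\tfrac12|\psi_0|,\qquad\min(|U_z|,|U_{0,z}|)\ge\tfrac12|z|a\quad\text{on the support of }\psi_1.\tag{26}$$

The cutoffs do not change the expansion. Indeed, the $n$-th cutoff differs from $1$ only where $s\ge c_n\zeta$, and all derivatives of the coefficients of $w_n$ are $O(\zeta^M)$ for every $M$. Thus $\psi$ has the expansion of Lemma 4.2, and $|\nabla^jU|\le C_j\rho^{-j}$ for all $j$.

**An approximate stress.** By Borel's construction, with cutoffs $\chi_0(s/\epsilon'_n)$, we sum the series for $p$ and for $\sigma-I$. We multiply both sums by $\chi_0(\rho/(1-z^2))$. This confines them to the unit ball. It does not change their expansions, since the coefficients are flat at $z=\pm1$.

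We next match the series of Section 4.2. By (25), its difference with the Taylor series in $z$ of the tensor just constructed has coefficients which are smooth in $y$, flat at $y=0$, and zero for $\rho\ge1$. We sum this difference in $z$ by Borel's construction, multiply it by $\chi_0(z/(1-\rho^2))$, and add it. The added term is smooth, flat on the axis, and supported in the unit ball.

We obtain a tensor $\sigma^a$, equal to $I$ for $r\ge1$, which has both prescribed expansions. Consequently:

- the residual $h=\mathcal L_U\sigma^a$ is smooth, and flat on $Z$;
- the field $R\,U\cdot\nabla U-\Delta U+\nabla p-G\operatorname{div}\sigma^a$ is smooth, since its expansion $(p_z-\Phi)e_z$ contains only integer powers of $s$.

Here $U\in W^{2,1}$ and $p,\sigma^a\in W^{1,1}$, so no distribution supported on the axis appears.

**The exact stress.** The following lemma is proved in Appendix C.

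**Lemma 4.3.** *If $h$ is smooth and flat on $Z$, then so is*

$$\sigma^\flat=-\int_0^\infty e^{-2t}\bar F_t\,(h\circ Y_{-t})\,\bar F_t^T\,dt.$$

By construction, $\mathcal L_U(\sigma^a+\sigma^\flat)=0$. We apply (3) to this time-independent tensor and let $t\to\infty$. By Lemma 3.1, the first term of (3) tends to zero in $L^1$. Thus $\sigma^a+\sigma^\flat=\Sigma$. As $\sigma^\flat$ is smooth and supported in the unit ball, all the claims follow. ∎

## 5. Uniqueness and long-time behavior

### 5.1. Integrability of the relative dissipation

**Proposition 5.1.** *Let $\eta$ be small enough, depending on $R$, $G$ and $\mathcal D$. Let $(U,\Sigma,f)$ be given by Proposition 4.1, and let $g\in H^{-1}$. Every global solution of (2) with force $f+g$ satisfies*

$$\int_0^T\|\nabla(u-U)\|_{L^2}^2\,dt\le C_0+4T\|g\|_{H^{-1}}^2\qquad(T>0),\tag{27}$$

*where $C_0$ depends on the initial condition but not on $T$.*

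*Proof of Proposition 5.1.* We subtract the two momentum equations and test with $v=u-U$:

$$\int_0^TE+G\int_0^T\!\!\int(\sigma-\Sigma):\nabla v\le\frac R2\|v(0)\|_{L^2}^2-R\int_0^T\!\!\int v\cdot(\nabla U)v+\int_0^T\langle g,v\rangle.$$

The terms containing $R$ are absent if $R=0$. By (8) and $a\lesssim\eta|\ln r|$, we have $\|\nabla U\|_{L^{3/2}}\lesssim\eta$. By Sobolev's inequality, the inertial term is at most $CR\eta\int_0^TE$.

Using (3) and (12), we split $\sigma-\Sigma$ into three parts.

*The initial stress.* The first term $\sigma^{\rm in}$ of (3) is positive semidefinite. By (7),

$$\frac12\frac d{dt}\int\operatorname{tr}\sigma^{\rm in}=\int\sigma^{\rm in}:(\nabla u-I)\le\int\sigma^{\rm in}:\nabla v.$$

Its contribution to $\iint(\sigma-\Sigma):\nabla v$ is thus at least $-\frac12\int\operatorname{tr}\sigma(0)$.

*The stress created after time $0$.* This part is

$$2\int_0^te^{-2(t-s)}\big(F_{t,s}F_{t,s}^T-\bar F_{t-s}\bar F_{t-s}^T\big)ds.$$

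We apply Proposition 3.1 on $[s,T]$ to the three coordinate vectors, and integrate in $s$. The contribution is at least $-6\|\kappa\|_{L^1}\int_0^TE$.

*The tail of (12).* By Lemma 3.1, the part of (12) beyond time $t$ has $L^2$ norm $O(e^{-t/12})$. Its contribution is at least $-C(\int_0^TE)^{1/2}$.

We choose $\eta$ such that $CR\eta+6G\|\kappa\|_{L^1}\le\frac14$. This choice does not depend on the admissible field, so it can be made before applying Proposition 4.1. Young's inequality then gives (27). ∎

### 5.2. Proof of Theorem 1.1

Item 1 follows from Proposition 4.1 and (12).

We first record a continuity property. Fix $A>0$, and consider a sequence of velocity fields and of times $t$ along which $\int_{t-A}^tE\to0$. By Gronwall's lemma, the backward trajectories of $u$ and $U$ issued from the same point at time $t$ differ on $[t-A,t]$ by at most $C_A\int_{t-A}^t|v(s,X_{s,t})|\,ds$. This tends to zero in $L^2$. Since $\nabla U$ is uniformly continuous,

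$$\int_{t-A}^t|\nabla u(s,X_{s,t})-\nabla U(Y_{s-t})|\,ds\to0\quad\text{in measure}.$$

A second application of Gronwall's lemma gives

$$\sup_{0\le s\le A}|F_{t,t-s}-\bar F_s|\to0\quad\text{in measure}.\tag{28}$$

Let $\Sigma_A$ denote the integral (12) restricted to $[0,A]$.

*Item 3.* By (27), $\int_0^\infty E<\infty$, so (28) holds as $t\to\infty$. The energy identity

$$\frac d{dt}\Big(\frac R2\|u\|_{L^2}^2+\frac G2\int\operatorname{tr}\sigma\Big)+\|\nabla u\|_{L^2}^2+G\int\operatorname{tr}(\sigma-I)=\int f\cdot u$$

shows that $\sigma(t)$ is bounded in $L^1$.

We now write (3) with initial time $t-A$. By (28), the integral term tends to $\Sigma_A$ in measure. The other term is at most $(\bar m_A+o(1))^2$ times a function bounded in $L^1$, where $o(1)$ tends to zero in measure. As $A\to\infty$, we have $\bar m_A\to0$ and $\Sigma_A\to\Sigma$ in measure. Hence $\sigma(t)\to\Sigma$ in measure. Since $\Sigma\notin L^\infty$, it follows that $\|\sigma(t)\|_{L^\infty}\to\infty$.

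*Item 2.* This is item 3 applied to a time-independent solution.

*Item 4.* Choose $A$ such that $\|\Sigma_A\|_{L^\infty}>M$. Suppose that the claim fails for a sequence $g_j\to0$, with solutions $(u_j,\sigma_j)$. By (27), there are times $t_j$ such that

$$\|\sigma_j(t_j)\|_{L^\infty}\le M,\qquad\int_{t_j-A}^{t_j}\|\nabla(u_j-U)\|_{L^2}^2\le4A\|g_j\|_{H^{-1}}^2+1/j.$$

By (3) and (28), $\sigma_j(t_j)$ dominates a positive tensor which tends to $\Sigma_A$ in measure. This is a contradiction. ∎

**Remark 5.1 (Numerical schemes).** For this force, suppose that a sequence of discrete stationary states converges almost everywhere to a stationary solution in the sense of Definition 1.1. The limit is then $(U,\Sigma)$, so the maximum of the discrete stress diverges. This holds for any discretization, including the schemes of [5] and those based on the log-formulation [8]. The free energy does not detect the singularity: it is finite at $(U,\Sigma)$, because $\Sigma\in L^1$ and $\Sigma\ge cI$ for some $c>0$.

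**Remark 5.2 (Scope of the result).** The force depends on the parameters, and places the stagnation point exactly at the coil-stretch threshold. For nearby forces we prove only item 4. We do not treat two-dimensional flows, benchmark geometries, or weak solutions whose velocity is not Lipschitz. Nor do we decide whether a given strong solution breaks down in finite or in infinite time.

## Appendix A. Proof of Lemma 1.1

The symmetric decreasing rearrangement of $|g|$ is at most its own average over the ball of radius $r$, hence at most $C[g]r^{-2}$. The functions $|v\circ X|$ and $|v|$ have the same rearrangement. Thus (4) follows from the Hardy–Littlewood, Hardy and Pólya–Szegő inequalities.

The first bound in (5) follows from Hölder's inequality, since $\frac23=\frac47+\frac2{21}$ and $m^{21/2}\le m^2$. The second follows by scaling, because $(r/\rho)^{7/4}$ is integrable on the unit sphere. Finally,

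$$\int_A\frac1{r\rho}\lesssim r_1+r_1^{-2/7}|A|^{3/7},$$

and the choice $r_1=|A|^{1/3}$ gives the third. ∎

## Appendix B. Proof of Lemma 4.1

Introduce a time variable by $\dot r=g(r)$. The endpoint $r=1$ corresponds to $t=+\infty$ if $g>0$, and to $t=-\infty$ if $g<0$. For each $j$, the logarithmic time derivative of $\varpi\tau^{-j}$ tends to zero there. For $j$ large, $W=w/(\varpi\tau^{-j})$ therefore satisfies

$$\dot W=-(\Lambda+o(1))W+O(1).$$

If $g>0$, all solutions are bounded as $t\to+\infty$. If $g<0$, Duhamel's formula from $-\infty$ gives a bounded solution, and all other solutions grow exponentially as $t\to-\infty$.

The derivative $w'$ solves an equation of the same form, with $M+g'I$ in place of $M$ and $h'-M'w$ in place of $h$. If $g>0$, we conclude by induction. If $g<0$, the identity $w'=(h-(\Lambda+M)w)/g$ shows that the weighted version of $w'$ grows subexponentially in $|t|$. It is therefore the bounded solution, and we again conclude by induction. ∎

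## Appendix C. Proof of Lemma 4.3

The set $Z$ is invariant under $Y_t$, so $\sigma^\flat=0$ on $Z$. On the complement of $Z$, let $\Theta=|z|\rho^2(1-r)$. Then

$$\operatorname{dist}(x,Z)^4\lesssim\Theta\lesssim\operatorname{dist}(x,Z).$$

Hence all derivatives of $h$ are $O(\Theta^M)$ for every $M$.

We claim that, for every $\mu>0$ and $j\ge1$,

$$\Theta(Y_tx)\le C_\mu e^{\mu|t|}\Theta(x),\qquad|\nabla^jY_t(x)|\le C_{j,\mu}e^{\mu|t|}\Theta(x)^{-c_j}\qquad(t\in\mathbb R),\tag{29}$$

with $c_j$ independent of $\mu$. Granting this, we differentiate $\sigma^\flat$ under the integral sign, choosing first $M$ large and then $\mu$ small. Every derivative of $\sigma^\flat$ is then $O(\Theta^M)$ for all $M$, which proves the lemma.

**The first bound in (29).** The function $\psi$ is constant along trajectories. By (26), $\Theta$ is comparable to $|\psi|(1-r)/a$. The ratio $(1-r)/a$ is bounded above and below on each ball $\{r\le r_1\}$ with $r_1<1$. Its logarithmic derivative along $U$ tends to zero as $r\to1$. This proves the bound, and also the reverse bound obtained by exchanging $x$ and $Y_tx$.

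**Critical points.** In the meridian quadrant $z>0$, $\rho>0$, we have $\psi_0=\frac12r^3a\cos\varphi\sin^2\varphi$, where $\varphi$ is the polar angle. With $\ell=\eta\ln r\in(-1,0)$,

$$\frac{d\ln(r^3a)}{d\ln r}=3-\eta\,Q(\ell)\big(\ell^{-2}+(1+\ell)^{-2}\big).$$

The function multiplying $\eta$ is bounded on $(-1,-\frac12]$. On $[-\frac12,0)$ it has positive derivative and tends to infinity. For small $\eta$, $\psi_0$ thus has a single critical point in the quadrant, and it is a nondegenerate maximum. The situation is symmetric for $z<0$.

By (26), $\psi=\psi_0$ near these two points, and $|\nabla\psi|\gtrsim|\psi|$ away from them. Near them, in Morse coordinates, the flow runs along circles with a smooth nonvanishing angular velocity. There, $|\nabla Y_t|\lesssim1+|t|$.

**The second bound in (29).** Outside invariant neighborhoods of the critical points, we use the orthogonal frame formed by $U$, $W=\nabla\psi/|\nabla\psi|^2$ and $e_z\times x$. Since $\rho|U|=|\nabla\psi|$, the lengths of these vectors and their inverses are $O(|\psi|^{-c})$.

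The first and third vectors are invariant under the flow. Since $U\cdot\nabla\psi=0$ and $W\cdot\nabla\psi=1$, the Lie bracket of $U$ and $W$ is a multiple of $U$, with a coefficient $O(|\psi|^{-c})$. Hence, with a larger $c$,

$$|\nabla Y_t|\lesssim(1+|t|)\,|\psi|^{-c}.\tag{30}$$

Choose $r_\mu<1$ such that $|\nabla U|\le\mu$ for $r\ge r_\mu$. We apply (30) between the first and the last visit of the trajectory to $\{r\le r_\mu\}$, where $|\psi|\ge c_\mu\Theta$. We apply Gronwall's lemma before and after. Together with the first bound, and since $\mu$ is arbitrary, this proves the case $j=1$.

Finally, $\nabla^jY_t$ solves the linearized flow equation with a source which is polynomial in the lower derivatives of $Y_t$ and in the $\nabla^iU(Y_t)$. Since $|\nabla^iU|\lesssim\Theta^{-i}$, Duhamel's formula proves (29) by induction on $j$. ∎

## References

[1] M. Bajaj, M. Pasquali, J. R. Prakash, Coil-stretch transition and the breakdown of computations for viscoelastic fluid flow around a confined cylinder, *J. Rheol.* 52 (2008), 197–223.

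[2] P. Becherer, A. N. Morozov, W. van Saarloos, Scaling of singular structures in extensional flow of dilute polymer solutions, *J. Non-Newtonian Fluid Mech.* 153 (2008), 183–190.

[3] J. A. Biello, B. Thomases, Equilibrium circulation and stress distribution in viscoelastic creeping flow, arXiv:1512.03340.

[4] J. Binns, A. Wynn, Global stability of Oldroyd-B fluids in plane Couette flow, arXiv:2308.06001.

[5] S. Boyaval, T. Lelièvre, C. Mangoubi, Free-energy-dissipative schemes for the Oldroyd-B model, *ESAIM: M2AN* 43 (2009), 523–561.

[6] L. Chupin, S. Martin, Mathematical analysis of the stationary Oldroyd model with diffusive stress, arXiv:1311.4032.

[7] C. R. Doering, B. Eckhardt, J. Schumacher, Failure of energy stability in Oldroyd-B fluids at arbitrarily low Reynolds numbers, *J. Non-Newtonian Fluid Mech.* 135 (2006), 92–96.

[8] R. Fattal, R. Kupferman, Constitutive laws for the matrix-logarithm of the conformation tensor, *J. Non-Newtonian Fluid Mech.* 123 (2004), 281–285.

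[9] C. Guillopé, J.-C. Saut, Existence results for the flow of viscoelastic fluids with a differential constitutive law, *Nonlinear Anal.* 15 (1990), 849–869.

[10] B. Jourdain, C. Le Bris, T. Lelièvre, F. Otto, Long-time asymptotics of a multiscale model for polymeric fluid flows, *Arch. Ration. Mech. Anal.* 181 (2006), 97–148.

[11] F.-H. Lin, C. Liu, P. Zhang, On hydrodynamics of viscoelastic fluids, *Comm. Pure Appl. Math.* 58 (2005), 1437–1471.

[12] J. M. Rallison, E. J. Hinch, Do we understand the physics in the constitutive equation?, *J. Non-Newtonian Fluid Mech.* 29 (1988), 37–55.

[13] M. Renardy, Existence of slow steady flows of viscoelastic fluids with differential constitutive equations, *Z. Angew. Math. Mech.* 65 (1985), 449–451.

[14] M. Renardy, A comment on smoothness of viscoelastic stresses, *J. Non-Newtonian Fluid Mech.* 138 (2006), 204–205.

[15] M. Renardy, B. Thomases, A mathematician's perspective on the Oldroyd B model: progress and future challenges, *J. Non-Newtonian Fluid Mech.* 293 (2021), 104573.

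[16] B. Thomases, M. Shelley, Emergence of singular structures in Oldroyd-B fluids, *Phys. Fluids* 19 (2007), 103103.
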